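# Kawamata's theorem on small contractions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth variety of dimension $2k$ with a flipping contraction whose exceptional locus has the least possible dimension, $k$. We prove that this locus is a disjoint union of copies of $\mathbb P^k$ with normal bundle $\mathcal O(-1)^{\oplus k}$, so the flip is standard and smooth. For $k=2$ this is Kawamata's theorem of 1989. More generally, we determine, over a general point of the centre, every birational contraction that attains equality in the Ionescu–Wiśniewski inequality. The main step is to show that the scheme of lines in the fibre is reduced. We deduce this from a congruence modulo $p^{2m}$ between Gromov–Witten invariants of degrees $p^m$ and $p^{m-1}$.

## 1. Introduction

We work over $\mathbb C$. Kawamata [Ka1] proved that a flipping contraction of a smooth fourfold contracts disjoint planes with normal bundle $\mathcal O(-1)^{\oplus2}$. Kachi [K1] classified a class of semistable fourfold flips by reducing them to this theorem. Flips are now known to exist in all dimensions [BCHM], and to terminate when the boundary is big [Ha]. Those results do not describe the flips themselves. Here we extend Kawamata's description to all dimensions.

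Let $X$ be a smooth quasi-projective variety of dimension $n$. Let $f:X\to Y$ be a projective birational morphism to a normal quasi-projective variety, with $-K_X$ $f$-ample. Put
$$\ell=\min\{-K_X\cdot C : C \text{ a rational curve contracted by } f\}.$$
Let $Z$ be an irreducible component of $f(\operatorname{Exc}f)$. Let $s=\dim Z$, and let $k$ be the dimension of the general fibre over $Z$. Ionescu [Io] and Wiśniewski [Wi] proved
$$2k+s\ \ge\ n+\ell-1. \tag{1}$$

To my knowledge, the best previous results on the case of equality are these.

* For divisorial elementary contractions, Andreatta and Occhetta [AO] characterised smooth blow-ups by their length.
* Kawamata [Ka1] settled small contractions of fourfolds. Andreatta, Ballico and Wiśniewski [ABW, AW] extended this to exceptional loci of codimension two, when $K_X+\ell L$ is $f$-trivial for a line bundle $L$. The base point freeness theorem of [AW] requires $k\le\ell+1$.
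* In general, Höring and Novelli [HN], using [CMSB], proved that the *normalisation* of each component of the general fibre is $\mathbb P^k$.

In codimension at least three, this left open whether the fibre is irreducible, whether it is smooth, what its normal bundle is, and what the flip is.

**Theorem A.** *Suppose that equality holds in (1), and put $c=n-s-k$. Then over a dense open subset of $Z$, the reduced exceptional locus $E$ is smooth over $Z$ with fibres $\mathbb P^k$, and $N_{E/X}$ restricts to $\mathcal O(-1)^{\oplus c}$ on each fibre.*

For $c\ge2$, the flip near this open set is therefore the standard one: blow up $E$ and contract the other ruling.

**Corollary B.** *Suppose that $n=2k\ge4$ and $\dim\operatorname{Exc}f\le k$. Then $\operatorname{Exc}f$ is a disjoint union of copies of $\mathbb P^k$ with normal bundle $\mathcal O(-1)^{\oplus k}$. The singularities of $Y$ are analytically cones over the Segre variety $\mathbb P^k\times\mathbb P^{k-1}$. The flip is smooth, and it replaces each $\mathbb P^k$ by a $\mathbb P^{k-1}$ with normal bundle $\mathcal O(-1)^{\oplus(k+1)}$.*

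**Corollary C.** *In Corollary B, suppose also that $f$ is a morphism over a smooth curve, and that the fibres of $X$ over the curve are reduced simple normal crossing divisors. Let a component $F$ of $\operatorname{Exc}f$ lie on exactly $r$ components of a fibre. Then $1\le r\le k$, each of these components restricts to $\mathcal O_F(-1)$, and the other components cut out a hypersurface of degree $r$ in $F$.*

For $k=2$, the cases $r=2$ and $r=1$ are Kachi's types (A) and (B).

**Method.** Consider the hypersurface
$$x_1y_1+\dots+x_ky_k=t^m$$
in $\operatorname{Tot}(\mathcal O_{\mathbb P^k}(-1)^{\oplus k})\times\mathbb A^1$, with $m\ge 2$ (see [K2] for $k=2$). It has one singular point, and it contains a flipping $\mathbb P^k$ with the numerical data of Corollary B. Its scheme of lines has multiplicity $m$. The difficulty is to exclude such multiplicities when $X$ is smooth.

Suppose for simplicity that the fibre is irreducible, with self-intersection $b$, and that its scheme of lines has multiplicity $\lambda$. We show that a certain Gromov–Witten invariant of degree $d$ equals $\pm\lambda(\lambda b)^{d-1}/d^{k+1}$. Integrality of holomorphic Euler characteristics then gives, for odd primes $p$,
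$$(\lambda b)^{p^m}\equiv(\lambda b)^{p^{m-1}}\pmod{p^{2m}}\qquad\text{for all }m.$$
This forces $\lambda b\in\{0,\pm1\}$, and a second congruence excludes $0$. The idea of obtaining integrality from quantum K-theory comes from Givental–Tonita [GT] and from work of Chou and Lee on Gopakumar–Vafa invariants.

We do not describe the special fibres when $s>0$, and we prove nothing about termination.

## 2. Reduction to an isolated fibre

**Theorem 2.1.** *Let $X$ and $Y$ be projective, and suppose that $F=\operatorname{Exc}f$ is a single fibre, of dimension $k\ge2$. Suppose that $\ell:=2k+1-n$ is positive and that $-K_X\cdot C\ge\ell$ for every rational curve $C\subset F$. Then $F$, with its reduced structure, is $\mathbb P^k$, and $N_{F/X}\cong\mathcal O(-1)^{\oplus(n-k)}$.*

*Proof that Theorem 2.1 implies Theorem A.* Shrink $Y$ so that $f(\operatorname{Exc}f)=Z$ is smooth and $E\to Z$ is flat with reduced fibres. Cut $Y$ by $s$ general hyperplanes. We obtain $X'\to Y'$, with $X'$ smooth and $Y'$ normal, in which a general fibre $F=f^{-1}(y)$ over $Z$ is isolated. The canonical classes of $X'$ and $X$ agree on $F$.

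Near $y$, the map $X'\to Y'$ is the blow-up of an ideal. Compactify a neighbourhood of $y$ and extend the ideal. After blowing up away from a neighbourhood of $y$, we may assume that $Y'\setminus\{y\}$ is smooth and that the ideal is invertible there. Theorem 2.1 now applies if $k\ge2$. If $k=1$, then $X'$ is a surface and $F$ is a $(-1)$-curve.

Thus $E\to Z$ is smooth along $F$. Since $X'$ is transverse to $E$, we have $N_{E/X}|_F=N_{F/X'}$. ∎

Until the end of §6.2 we assume the hypotheses of Theorem 2.1. Put
$$c=n-k=k+1-\ell,\qquad h=-K_X/\ell\in H^2(X,\mathbb Q).$$
A *line* is a rational curve $C\subset F$ with $h\cdot C=1$. Let $F_i$ be the irreducible components of $F$, and $\nu_i:P_i\to F_i$ their normalisations.

Let $\mathcal M_r(d)$ be the stack of $r$-pointed genus zero stable maps to $X$ whose class $\beta$ satisfies $f_*\beta=0$ and $h\cdot\beta=d$. It is proper, of virtual dimension $n-3+r+d\ell$. For $d>0$, these maps land set-theoretically in $F$. Let $M=\mathcal M_0(1)$ be the scheme of lines.

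The following lemma is essentially contained in [HN].

**Lemma 2.2.**

1. *Every rational curve in $F$ has integral $h$-degree.*
2. *$P_i\cong\mathbb P^k$, and $\nu_i^*h$ is the hyperplane class.*
3. *$M$ is a local complete intersection of dimension $2k-2$. Its components are the birational images $M_i$ of the Grassmannians $G_i$ of lines in $P_i$.*

*Proof.* Let $C\subset F$ be a rational curve with $-K_X\cdot C>\ell$. At its normalisation, $\operatorname{Hom}(\mathbb P^1,X)$ has dimension at least $n+\ell+1=2k+2$. All deformations stay in $F$, so fixing the images of two points leaves dimension at least $2$. By bend and break [Ko, II.5], $C$ degenerates to a non-integral cycle of rational curves through these two points. Induction on the degree proves (1), and shows that every point of $C$ lies on a line. Since $F$ is covered by rational curves [Ka2], it is covered by lines.

Every component of $M$ has dimension at least $n-3+\ell=2k-2$. Lines cannot break, so only finitely many pass through two distinct points. Hence a component that sweeps out $F'\subset F$ has dimension at most $2\dim F'-2$. So each component has dimension $2k-2$ and sweeps out some $F_i$ of dimension $k$, and every $F_i$ occurs.

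Such a component lifts to an unsplit family of rational curves on $P_i$ that joins two general points. By [CMSB] (see also [HN, §2]), a normal projective variety with such a family is a projective space, and the family consists of its lines. Finally, $M$ has the expected dimension, so it is a local complete intersection. ∎

It follows that $[M]^{\rm vir}=[M]=\sum\lambda_i[M_i]$, with positive integers $\lambda_i$. Write $\lambda=(\lambda_i)$, and write $[u]=\sum u_i[F_i]$ for a vector $u$. Define
$$b_{ij}=\int_X[F_i][F_j]\,h^{\ell-1},\qquad B=(b_{ij}),\qquad A=\operatorname{diag}(\lambda)\,B.$$
The $b_{ij}$ are integers, as one sees by computing on $P_j$. The matrix $A$ is self-adjoint for the inner product $(u,v)=\sum u_iv_i/\lambda_i$. In particular, it is diagonalisable with real eigenvalues.

Sections 3–5 prove that every $\lambda_i$ equals $1$.

## 3. Gromov–Witten invariants of the contraction

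We use even rational cohomology, and say that classes in $H^{2i}$ have degree $i$. Classes of degree greater than $k$ vanish on $F$, so they pull back to zero on $\mathcal M_r(d)$ for $d>0$.

The classes with $f_*\beta=0$ form a face of the cone of curves. We may therefore specialise the Novikov variable $Q^\beta$ to $q^{h\cdot\beta}$ on this face, and to $0$ elsewhere. The standard identities of genus zero Gromov–Witten theory [Be, Pa] remain valid. In particular, we have an associative small quantum product $*$, which is polynomial in $q$.

### 3.1. The quantum product and the J-function

The push-forward of $[\mathcal M_2(d)]^{\rm vir}$ to $F\times F$ has dimension $2k+(d-1)\ell$. It therefore vanishes for $d\ge2$. For $d=1$ it is $\sum\lambda_i[F_i\times F_i]$. By the divisor equation,
$$h*\gamma=h\gamma+q\sum_i\lambda_i\Big(\int_{F_i}\gamma\Big)[F_i].$$
Iterating gives
$$h^{*(k+1)}=h^{k+1}+q[\lambda],\qquad h^{*\ell}*[u]=h^\ell[u]+q[Au]. \tag{2}$$

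Let $S(\gamma)=\sum_{d\ge0}q^dS_d(\gamma)$, where $S_0(\gamma)=\gamma$ and
$$S_d(\gamma)=\operatorname{ev}_{1*}\Big(\frac{\operatorname{ev}_2^*\gamma}{z-\psi_1}\cap[\mathcal M_2(d)]^{\rm vir}\Big).$$
The small $J$-function is $S(1)=\sum q^dJ_d$. The quantum differential equation is $(h+zq\partial_q)S(\gamma)=S(h*\gamma)$. Together with (2), it gives for $d\ge1$
$$(h+dz)^{k+1}J_d=S_{d-1}([\lambda]),\qquad (h+dz)^\ell S_d([u])=S_{d-1}([Au]).$$
Hence
$$J_d=\frac{[A^{d-1}\lambda]}{(h+dz)^{k+1}\prod_{i=1}^{d-1}(h+iz)^\ell}. \tag{3}$$

### 3.2. A Calabi–Yau twist

For $r,d\ge1$, let $\pi:\mathcal C\to\mathcal M_r(d)$ be the universal curve and $g:\mathcal C\to X$ the universal map. The Picard space of $\pi$, rigidified along the first section, is étale with torsion-free fibres. Multiplication by $\ell$ on it is therefore an open immersion. By Lemma 2.2(1), there is a unique rigidified line bundle $\mathcal L$ with
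$$\mathcal L^{\otimes\ell}\cong g^*\omega_X^{-1}\otimes\pi^*\operatorname{ev}_1^*\omega_X.$$
It has total degree $d$ on each fibre, and non-negative degree on each component. Thus
$$V=R^1\pi_*\mathcal L^{-1}$$
is a vector bundle of rank $d-1$. It is compatible with forgetting marked points other than the first. We write $e(V)$ for its top Chern class.

For a class $\gamma$ of degree $k$, put
$$I_d(\gamma)=\int_{[\mathcal M_1(d)]^{\rm vir}}e(V)^\ell\operatorname{ev}^*\gamma\ \psi^{k-1},\qquad N_d(\gamma)=\int_X\gamma\,[A^{d-1}\lambda].$$

**Proposition 3.1.** *For odd $d$, we have $I_d(\gamma)=N_d(\gamma)/d^{k+1}$.*

*Proof.* We apply the hypergeometric modification theorem [CG; CCIT, §4] to $\ell$ copies of a line bundle with first Chern class $-h$, and to the inverse equivariant Euler class with parameter $t$. It states that, if
$$1+\sum_{d\ge1}q^dJ_d\prod_{i=0}^{d-1}(t-h-iz)^\ell \tag{4}$$
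is $1+O(z^{-2})$, then (4) is the twisted small $J$-function.

For $\ell>1$ our bundle is only a $\mathbb Q$-line bundle, but the theorem still applies. Its proof uses only the Grothendieck–Riemann–Roch expression for the twisting class, which depends only on $h$, and the integrality of the degrees $h\cdot\beta$.

By (3), the series (4) is $1+O(z^{-k-1})$. The coefficient of $q^d$ in the twisted $J$-function is
$$(t-h)^\ell\operatorname{ev}_*\left(\frac{\big(\sum_ic_i(V)(t-\operatorname{ev}^*h)^{d-1-i}\big)^\ell}{z(z-\psi)}\cap[\mathcal M_1(d)]^{\rm vir}\right).$$
Equate this with the coefficient in (4) and cancel $(t-h)^\ell$. Pair with $\gamma$, using $h\gamma|_F=0$, and set $t=0$. The result is
$$I_d(\gamma)\,z^{-k-1}=(-1)^{\ell(d-1)}N_d(\gamma)\,(dz)^{-k-1}.\qquad∎$$

## 4. The congruence

**Proposition 4.1.** *Let $\alpha\in K^0(X)$ satisfy $\operatorname{ch}\alpha=\gamma+(\text{higher terms})$, with $\gamma$ of degree $k$. Let $d>1$ be a power of an odd prime $p$. Then*
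$$N_d(\gamma)-N_{d/p}(\gamma)\in d^2\,\mathbb Z.$$

*Proof.* Let $\mathcal M=\mathcal M_1(d)$, with virtual structure sheaf $\mathcal O^{\rm vir}$ [Le]. Let $\mathbb L$ be the cotangent line at the marked point. Consider the integers
$$\chi_j=\chi(\mathcal M,\mathcal O^{\rm vir}\otimes W^{(j)}),\qquad W^{(j)}=(\Lambda_{-1}V^\vee)^{\otimes\ell}\otimes\operatorname{ev}^*\alpha\otimes\mathbb L^j.$$
We shall show that, for $j\equiv2\pmod d$, the integer $\chi_j$ is a polynomial in $j$ of the form
$$\chi_j=\Big(I_d(\gamma)-\frac{I_{d/p}(\gamma)}{p^{k+1}}\Big)\frac{j^{k-1}}{(k-1)!}+O(j^{k-2}). \tag{5}$$
This suffices. The $(k-1)$-st finite difference of $\chi_j$ with step $d$ is an integer. By (5) and Proposition 3.1, it equals $(N_d(\gamma)-N_{d/p}(\gamma))/d^2$.

We use the virtual Kawasaki–Riemann–Roch formula [To]:
$$\chi_j=\sum_\Sigma\int_{[\Sigma]^{\rm vir}}\frac{\operatorname{ch}(\operatorname{Tr}W^{(j)})\operatorname{td}(T_1)}{\operatorname{ch}(\operatorname{Tr}\Lambda_{-1}T_{\ne1}^\vee)}. \tag{6}$$
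The notation is as follows.

* $\Sigma$ runs over the connected components of the inertia stack. Its points are stable maps $(C,x,g)$ with an automorphism $\sigma$.
* $W_\xi$ is the part of a K-class $W$ on which $\sigma$ has eigenvalue $\xi$, and $\operatorname{Tr}W=\sum\xi W_\xi$.
* $T$ is the virtual tangent class of $\mathcal M$.
* $[\Sigma]^{\rm vir}$ is defined by the invariant part of the obstruction theory.

Let $\zeta$ be the eigenvalue of $\sigma$ on $\mathbb L$, and $m$ its order. The contribution of $\Sigma$ is $\zeta^j$ times a polynomial in $j$. Note that $\operatorname{ch}(\operatorname{ev}^*\alpha)=\operatorname{ev}^*\gamma$.

**Step 1: sorting the components.** We follow the description in [GT].

Since $C$ is a tree and $\sigma$ fixes $x$, the stabiliser in $\langle\sigma\rangle$ of a node preserves its two branches. Call the node *balanced* if this stabiliser acts trivially on the tensor product of the two tangent lines. An unbalanced node cannot be smoothed equivariantly. So the unbalanced nodes form a finite étale cover of $\Sigma$.

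Cut $C$ at its unbalanced nodes, and let $C_0$ be the piece that contains $x$. A power of $\sigma$ that acts trivially on one component of $C_0$ acts trivially on the adjacent ones, by balancing. Thus $\langle\sigma\rangle$ acts on $C_0$ through a cyclic group of order $m$. This group fixes $x$, one further smooth point $x'$ of $C_0$ (if $m>1$), and the nodes of the chain joining them. It acts freely elsewhere.

The map $g$ factors through the genus zero curve $C/\langle\sigma\rangle$. By uniqueness, $\mathcal L|_C$ is pulled back from this quotient. So the stabiliser of any point of $C$ acts trivially on the fibre of $\mathcal L$ there.

**Step 2: components with an unbalanced node.** We show that these contribute only constants to (5).

After a finite étale cover of $\Sigma$, choose an unbalanced node $w$ on $C_0$. Let $C''$ be the subcurve beyond $w$. By stability it has positive degree. Let $C'$ be the curve left after removing all translates of $C''$.

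*Suppose that $C'$ has degree zero.* Then $C'=C_0$, and its marked points are $x$ and the orbit of $w$. By stability, $m>1$ and this orbit is free. The quotient of $C_0$, marked by the images of $x,x',w$, is a stable three-pointed rational curve. Hence $C_0$ is $\mathbb P^1$ marked at $\infty$ and at the $m$-th roots of unity. It has no moduli, so $\psi=0$ rationally.

The $m$ translates of $C''$ have equal degree, so $m$ divides $d$. The contribution is therefore constant for $j\equiv2\pmod d$. Since $k\ge2$, it is $O(j^{k-2})$.

*Suppose that $C'$ has positive degree.* We claim that the contribution is zero. Our cover of $\Sigma$ is open and closed in a fibre product $\Sigma'\times_X\Sigma''$. Here $\Sigma'$ parametrises $C'$ with $\sigma$, and $\Sigma''$ parametrises $C''$ with the first power of $\sigma$ that preserves it.

The smoothing parameters of the nodes in the orbit of $w$ have no invariant part. Taking invariants in the normalisation sequence, the usual gluing formula shows that the virtual class is
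$$\Delta_X^!\big([\Sigma']^{\rm vir}\times[\Sigma'']^{\rm vir}\big).$$

The normalisation sequence for $\mathcal L^{-1}$ shows that $V$ contains the sum of the fibres of $\mathcal L^{-1}$ over the orbit of $w$ as a subbundle. This uses that every piece has positive degree. By Step 1, $V_1$ then contains the line subbundle $\mathcal L^{-1}|_w$, whose first Chern class is $\operatorname{ev}^*h-\operatorname{ev}_w^*h$. Since $\operatorname{ev}^*(h\gamma)=0$, the integrand in (6) is divisible by $\operatorname{ev}_w^*h^\ell$.

Both $\Sigma'$ and $\Sigma''$ evaluate into $F$. So, in homology, the operation $h^\ell\cap\Delta_X^!$ is cap product with the pull-back of a class in
$$H^{2n+2\ell}(F\times F,\ F\times F\setminus\Delta_F).$$
This group is zero, because $2n+2\ell=4k+2>\dim_{\mathbb R}(F\times F)$. This proves the claim.

**Step 3: the identity component.** Suppose from now on that all nodes are balanced. If $m=1$, then $\sigma=1$. The class $e(V)^\ell\operatorname{ev}^*\gamma\cap[\mathcal M]^{\rm vir}$ has dimension $k-1$. So the contribution is
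$$I_d(\gamma)\frac{j^{k-1}}{(k-1)!}+O(j^{k-2}). \tag{7}$$

**Step 4: cyclic covers.** For $m>1$, let $\Sigma_\zeta$ be the union of the remaining components with eigenvalue $\zeta$. Then $m$ divides $d$, and $C$ is the admissible cyclic cover of $C/\langle\sigma\rangle$ branched at the images of $x$ and $x'$. Taking the quotient defines
$$\rho:\Sigma_\zeta\to\mathcal M_2(d/m).$$
This is a base change of the corresponding map between stacks of prestable curves, which is flat of degree $1/m$. The relative obstruction theories agree. Hence, as in [GT],
$$\rho_*[\Sigma_\zeta]^{\rm vir}=\tfrac1m[\mathcal M_2(d/m)]^{\rm vir},\quad V_1=\rho^*V,\quad\psi=\tfrac1m\rho^*\psi_1,\quad\psi'=\tfrac1m\rho^*\psi_2. \tag{8}$$
Here $\psi'=c_1(\mathbb L')$, and $\mathbb L'$ is the cotangent line at $x'$. It has eigenvalue $\zeta^{-1}$. The class
$$\Omega_\zeta=e(V_1)^\ell\operatorname{ev}^*\gamma\cap[\Sigma_\zeta]^{\rm vir}$$
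has dimension $k$.

Deformation theory gives $T=R\pi_*(g^*T_X-\Omega_\pi(x)^\vee)$, where the dual is derived. Therefore
$$T-\ell V=\mathcal P-\mathbb L'^\vee,\qquad\mathcal P=R\pi_*\mathcal E,\qquad\mathcal E=g^*T_X+\ell\,\mathcal L^{-1}-\Omega_\pi(x+x')^\vee.$$
We claim that
$$\operatorname{rk}\mathcal P_\xi=0\quad\text{and}\quad c_1(\mathcal P_\xi)=c_1(\mathcal P_{\xi^{-1}})\qquad\text{for }\xi\ne1. \tag{9}$$

The class $\mathcal E$ has rank $n+\ell-1=2k$ and fibre degree zero, so $\operatorname{rk}\mathcal P=2k$. Its restrictions to $x$ and $x'$ have trivial action, and both have first Chern class $\ell\operatorname{ev}^*h$.

Let $\tau\ne1$ be a power of $\sigma$, acting on $\mathbb L$ by $\eta$. The Lefschetz–Riemann–Roch formula for $\pi$ (the form of Grothendieck–Riemann–Roch used in [Ts]) gives
$$\operatorname{ch}(\operatorname{Tr}_\tau\mathcal P)=\frac{\operatorname{ch}\mathcal E_x}{1-\eta e^\psi}+\frac{\operatorname{ch}\mathcal E_{x'}}{1-\eta^{-1}e^{\psi'}}+(\text{terms from fixed nodes}).$$
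The degree zero part is $2k$ for every $\tau$. This proves the first assertion of (9).

At a fixed node, the two branches have characters $\eta^{\pm1}$ and the smoothing parameter is invariant. So $\tau$ has trace $\eta+\eta^{-1}-1$ on the derived fibre of $\Omega_\pi^\vee$. Let $\delta$ be the divisor class of fixed nodes, pulled back from the stack of covers. The degree one part is then
$$\ell\operatorname{ev}^*h+\frac{2k\,\eta}{(1-\eta)^2}(\psi+\psi')+\frac{n+\ell+1-\eta-\eta^{-1}}{(1-\eta)(1-\eta^{-1})}\,\delta.$$
This is invariant under $\eta\mapsto\eta^{-1}$. Fourier inversion on the cyclic group gives the second assertion of (9).

Since $\frac1{1-\xi}+\frac1{1-\xi^{-1}}=1$, (9) implies
$$\frac{\operatorname{td}\mathcal P_1}{\operatorname{ch}(\operatorname{Tr}\Lambda_{-1}\mathcal P_{\ne1}^\vee)}=1+\frac{c_1(\mathcal P_1)}2+\sum_{\xi\ne1}\frac{c_1(\mathcal P_\xi)}{1-\xi}+\dots=1+\frac{c_1(\mathcal P)}2+\dots,$$
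where the dots denote terms of degree at least two. The summand $-\mathbb L'^\vee$ contributes the factor $1-\zeta^{-1}e^{\psi'}$ to (6). So the contribution of $\Sigma_\zeta$ is
$$(\zeta^j-\zeta^{j-1})\int_{\Omega_\zeta}\Big(\frac{j^k\psi^k}{k!}+\frac{j^{k-1}\psi^{k-1}c_1(\mathcal P)}{2(k-1)!}\Big)-\zeta^{j-1}\frac{j^{k-1}}{(k-1)!}\int_{\Omega_\zeta}\psi^{k-1}\psi'+O(j^{k-2}). \tag{10}$$

**Step 5: summation.** Replacing $\sigma$ by another generator of $\langle\sigma\rangle$ identifies the stacks $\Sigma_\zeta$ for the various $\zeta$ of order $m$. It also identifies all the classes in (10). So both integrals depend only on $m$.

Let $j\equiv2\pmod d$. Summing over the $\zeta$ of order $m$, we have $\sum\zeta^j=\sum\zeta^{j-1}$. The common value is $-1$ if $m=p$, and $0$ if $m$ is a higher power of $p$. Hence the first term of (10) cancels for every $m$, and the second survives only for $m=p$.

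For $m=p$, formula (8) and the dilaton equation give
$$\int_{\Omega_\zeta}\psi^{k-1}\psi'=\frac1{p^{k+1}}\int_{[\mathcal M_2(d/p)]^{\rm vir}}e(V)^\ell\operatorname{ev}_1^*\gamma\ \psi_1^{k-1}\psi_2=-\frac{I_{d/p}(\gamma)}{p^{k+1}}.$$
Adding (7) proves (5). ∎

## 5. The scheme of lines is reduced

**Lemma 5.1.** $A^2\lambda=\lambda$.

*Proof.* Let $p\nmid2\ell$ be prime. Apply Proposition 4.1 to $\alpha=[\mathcal O_{F_i}](1-\omega_X)^{\ell-1}$. For this class, $N_d(\gamma)=\ell^{\ell-1}(BA^{d-1}\lambda)_i$. Multiplying by $\lambda_i$, we obtain
$$A^{p^m}\lambda\equiv A^{p^{m-1}}\lambda\pmod{p^{2m}}\qquad(m\ge1). \tag{11}$$

Write $\lambda=\sum_a\lambda^{(a)}$ as a sum of eigenvectors of $A$ over a number field. Suppose that $a\ne0$ and $\lambda^{(a)}\ne0$. Choose $p\nmid2\ell$ unramified in this field, and a valuation $v$ with $v(p)=1$ and $v(a)=0$. Put $u=a^{p-1}$. Projecting (11) to the eigenspace of $a$ gives
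$$v(u^{p^{m-1}}-1)\ge2m-C,$$
with $C$ independent of $m$. For large $m$ this implies $v(u-1)>0$. If $u\ne1$, then
$$v(u^{p^{m-1}}-1)=v(u-1)+m-1,$$
which is a contradiction for large $m$. So $a$ is a root of unity. Since $a$ is real, $a=\pm1$.

It follows that $A^{p-1}\lambda=A^2\lambda=\lambda-\lambda^{(0)}$ for every odd $p$. In particular, $\lambda^{(0)}$ is an integer vector.

Now take $\alpha=(1-\omega_X)^k$, for which $N_d(\gamma)=\ell^k\sum_i(A^{d-1}\lambda)_i$. Proposition 4.1 with $d=p$ shows that $p^2$ divides $\sum_i\lambda_i^{(0)}$ for every $p\nmid2\ell$. Hence
$$0=\sum_i\lambda_i^{(0)}=(\lambda,\lambda^{(0)})=(\lambda^{(0)},\lambda^{(0)}),$$
and so $\lambda^{(0)}=0$. ∎

**Proposition 5.2.** *Every $\lambda_i$ equals $1$. Thus $M$ is reduced.*

*Proof.* Set $q=1$, and let $\mathfrak a$ be the kernel of restriction from the cohomology of $X$ to that of $F$. Quantum multiplication by a class in $\mathfrak a$ is ordinary multiplication. So $\mathfrak a$ is an ideal for $*$.

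By (2) and Lemma 5.1,
$$h^{*(k+1)}*(h^{*2\ell}-1)\equiv[A^2\lambda-\lambda]=0\pmod{\mathfrak a}.$$
Multiply by $h^{*(\ell-1)(k+1)}*[u]$ and use (2) again. We find that $[A^{k+1}(A^2-1)u]\in\mathfrak a$ for every $u$. If $[w]\in\mathfrak a$, then $Bw=0$ and hence $Aw=0$. Therefore
$$A^{k+2}(A^2-1)=0.$$

Since $A$ is self-adjoint, $A^2$ is an orthogonal projection. The standard basis is orthogonal, so the diagonal entries of $A^2$ are at most $1$:
$$\sum_j\lambda_i\lambda_jb_{ij}^2\le1.$$
The $i$-th row of $B$ is nonzero, because $(A^2\lambda)_i=\lambda_i\ne0$. Its entries are integers, so $\lambda_i=1$. Finally, a generically reduced local complete intersection is reduced. ∎

## 6. The geometry of the fibre

Let $\nu:P=\bigsqcup P_i\to X$ be the map given by the normalisation of $F$. Let $P^\circ\subset P$ be the preimage of the smooth locus of $F$. It maps isomorphically onto that locus.

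### 6.1. The normalisation is an immersion

The map $\varphi:\bigsqcup G_i\to M$ is finite and birational. Let $l$ be a line of $P$ that meets $P^\circ$. Then $l$ is the only preimage of $\varphi(l)$. The differential of $\varphi$ at $l$ is induced by
$$H^0(T_P|_l)\longrightarrow H^0(\nu^*T_X|_l), \tag{12}$$
after dividing both sides by $H^0(T_l)$. The map (12) is injective, so $\varphi$ is a closed immersion over a neighbourhood of $\varphi(l)$. It is surjective and $M$ is reduced, so it is an isomorphism there.

The lines contained in $P\setminus P^\circ$ form a set of dimension at most $2(k-1)-2$. Hence $M$ is smooth in codimension one. Being a local complete intersection, $M$ is normal. So $\varphi$ is an isomorphism.

For $l$ meeting $P^\circ$, consider the exact sequence
$$0\to T_P|_l\to\nu^*T_X|_l\to Q\to0.$$
Since (12) is bijective and $H^1(T_P|_l)=0$, we have $H^0(Q)=0$. In particular, $Q$ has no torsion. It has rank $c$ and degree $\ell-(k+1)=-c$, so $Q\cong\mathcal O(-1)^{\oplus c}$.

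Every point of $P$ lies on such a line. Hence $\nu$ is an immersion. Let $N$ be its normal bundle. A vector bundle on a projective space that is trivial on every line through one point is trivial [OSS, Theorem I.3.2.1]. Applying this to $N(1)$ gives
$$N|_{P_i}\cong\mathcal O(-1)^{\oplus c}. \tag{13}$$

### 6.2. The normalisation is injective

Let $D=\{(w,w')\in P\times P:w\ne w',\ \nu(w)=\nu(w')\}$. This set is closed, because $\nu$ is an immersion.

*The set $D$ is finite.* Otherwise there is a nonconstant map $(w,w'):\Gamma\to D$ from a smooth projective curve. Both $w$ and $w'$ are nonconstant, since $\nu$ is finite. Each $t\in\Gamma$ determines two distinct smooth branches of $F$. Restrict the ideal of the first branch to the second, and let $m(t)$ be its order of vanishing at $w'(t)$. Then $1\le m(t)<\infty$.

Put $m=\min_tm(t)$. Taking the terms of order $m$ defines a nonzero homomorphism
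$$w^*N^\vee\longrightarrow w'^*\operatorname{Sym}^m\Omega_P.$$
The source is ample by (13), and the dual of the target is ample. This is impossible.

*The set $D$ is empty.* Suppose that $(w,w')\in D$. Choose general lines $l\ni w$ and $l'\ni w'$. Gluing $w$ to $w'$ gives a stable map $l\cup l'\to X$.

Since $D$ is finite, the maps with reducible domain near this one form a set of dimension $2k-2$. On the other hand, $\mathcal M_0(2)$ has dimension at least $n-3+2\ell=2k-2+\ell$ at every point. So the map can be smoothed over a smooth curve.

The total space of this smoothing is a normal irreducible surface. It maps to $F$, and its image meets the smooth locus of $F$. The map therefore lifts to $P$. On $l$ and on $l'$ the lift is the inclusion, because these lines meet $P^\circ$. Evaluating at the node gives $w=w'$, a contradiction.

Thus $\nu$ is a closed embedding. The fibre $F$ is connected because $Y$ is normal, so $F\cong\mathbb P^k$. Together with (13), this proves Theorem 2.1, and hence Theorem A. ∎

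### 6.3. Proofs of the corollaries

*Proof of Corollary B.* Let $Z$ be a component of $f(\operatorname{Exc}f)$, of dimension $s$, with general fibre of dimension $k'$. By hypothesis $k'+s\le k$. By (1), $2k'+s\ge2k+\ell-1$. Hence $k'=k$, $s=0$ and $\ell=1$, and Theorem A applies to every nontrivial fibre $F$.

The normal bundle $N$ of $F$ is negative, and
$$H^1(T_F\otimes\operatorname{Sym}^mN^\vee)=H^1(N\otimes\operatorname{Sym}^{m+1}N^\vee)=0\qquad(m\ge1).$$
By the linearisation theorem of Grauert and Hironaka–Rossi [Gr, HR], a neighbourhood of $F$ is isomorphic to a neighbourhood of the zero section of $N$.

The total space of $N$ is one of the two small resolutions of the cone over $\mathbb P^k\times\mathbb P^{k-1}$. The other is $\operatorname{Tot}(\mathcal O_{\mathbb P^{k-1}}(-1)^{\oplus(k+1)})$. Its canonical class is relatively ample, so it is the flip. ∎

*Proof of Corollary C.* Let $D_1,\dots,D_r$ be the components that contain $F$. They cross normally, so $\bigoplus\mathcal O_F(-D_i)$ is a subbundle of $N^\vee=\mathcal O(1)^{\oplus k}$. Thus $r\le k$.

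Any $k$ forms of positive degree on $\mathbb P^k$ have a common zero. So every line subbundle of $\mathcal O(1)^{\oplus k}$ is isomorphic to $\mathcal O(1)$, and $\mathcal O_F(D_i)\cong\mathcal O(-1)$. The whole fibre restricts trivially to $F$, so the other components cut out a hypersurface of degree $r$. ∎
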